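\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Problem}[Proposition]{Problem}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\NC}{{\mathcal N}}
\newcommand{\MC}{{\mathcal M}}
\newcommand{\HC}{{\mathcal H}}
\newcommand{\uar}{{\uparrow}}
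\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}

\begin{document}

\title[Tensor products in cross characteristic]{{\bf Tensor products of cross characteristic\\ representations which contain\\ the regular representation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{Covering by tensor products}
By a classical theorem of Burnside, every irreducible complex representation of a finite group $G$ appears in some tensor power of a given faithful one. It is natural to ask how many factors are needed.

Fix an algebraically closed field $\FF$, and let $\ell\geq 0$ be its characteristic. The {\em McKay graph} $\MC(G,V)$ of an $\FF G$-module $V$ has the irreducible $\FF G$-modules as its vertices, with an arrow from $X$ to $Y$ whenever $Y$ is a composition factor of $X\otimes V$. For $\ell=0$, Liebeck, Shalev and Tiep \cite{LST1} conjectured that
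\begin{equation}\label{EDiam}
\diam\MC(G,V)\leq C\,\frac{\log|G|}{\log\dim V}
\end{equation}
for every non-abelian simple group $G$ and every nontrivial irreducible module $V$, where $C$ is an absolute constant. Gill \cite{Gi} proposed a stronger statement, in which the factors may differ: a tensor product of irreducible modules contains all irreducible modules as soon as its dimension exceeds $|G|^C$.

In characteristic zero these questions are now well understood. The bound (\ref{EDiam}) was proved for groups of Lie type of bounded rank in \cite{LST1}, and for alternating groups in \cite{LST2}, see also \cite{Se}. Larsen and Tiep \cite{LT} proved both conjectures for all simple groups of Lie type. For some special modules two factors already suffice, see \cite{HSTZ,MS}.

Much less is known if $\ell$ divides $|G|$. Modular McKay graphs underlie the tensor product Markov chains of \cite{BDLT}. A theorem of Bryant and Kov\'acs \cite{BK} shows that long enough tensor products have free summands, but the number of factors it requires is of the order of $|G|$. The proofs in \cite{LST1,LT} do not carry over, for two reasons. They rest on the character estimates of \cite{Gl,GLT,LT}, and we know of only partial analogues for Brauer characters, cf. \cite{BLST}. Moreover, Brauer characters record composition factors, and cannot detect submodules or summands. In the defining characteristic the statements are false, see Remark~\ref{RDef}. So for groups of Lie type the following question remains.

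\begin{Problem}\label{Prob}
Do the statements conjectured by Liebeck--Shalev--Tiep and by Gill hold for groups of Lie type in every non-defining characteristic?
\end{Problem}

We show that they do, with a constant independent of the characteristic. In fact we obtain the regular module as a direct summand.

\subsection{Notation}
From now on $G$ is a finite quasi-simple group with center $Z$, and $G/Z$ is of Lie type over a field with $q$ elements, of characteristic $p\neq\ell$. We write $\IBr(G)$ for the set of irreducible $\FF G$-modules. If $Z$ acts on a module through a homomorphism $\la:Z\to\FF^\times$, we call $\la$ its {\em central character}. The module induced from $\la$ is denoted by $\la\uar^G$. For simple $G$ this is the regular module $\FF G$.

\subsection{Statements of the main results}

\begin{Theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $G$ be a finite quasi-simple group of Lie type in characteristic $p\neq \ell$, and let $V_1,\dots,V_k\in\IBr(G)$ satisfy
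$$\dim V_1\cdots\dim V_k\geq |G|^C.$$
Then $V_1\otimes\dots\otimes V_k$ has $\la\uar^G$ as a direct summand, where $\la$ is the central character of the tensor product. In particular, if $G$ is simple then the tensor product has a nonzero free summand.
\end{Theorem}

The conclusion forces the dimension to be at least $|G/Z|$, so the theorem is best possible up to the value of $C$. It determines the diameters of McKay graphs up to a constant factor.

\begin{Corollary}\label{CMcKay}
There are absolute constants $c_1,c_2>0$ such that for every simple group $G$ of Lie type in characteristic $p\neq\ell$ and every nontrivial $V\in\IBr(G)$,
$$c_1\frac{\log|G|}{\log\dim V}\leq\diam\MC(G,V)\leq c_2\frac{\log|G|}{\log\dim V}.$$
\end{Corollary}

\begin{Corollary}\label{CRank}
There is an absolute constant $c_3$ such that, if $G$ is as in Theorem~\ref{main} and has rank $r$, then the conclusion of the theorem holds for any $k\geq c_3r$ nontrivial irreducible modules.
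\end{Corollary}

Our starting point is the method by which Kleshchev and Tiep \cite[Lemma 3.1 and \S8.4]{KT} prove that restrictions and tensor products are reducible in cross characteristic. They trace it to Saxl \cite{Sa} and to Bessenrodt and Kleshchev \cite{BeK}. One first restricts to a parabolic subgroup, where the characters of the unipotent radical are available for every $\ell\neq p$. Frobenius reciprocity turns the invariants found there into a homomorphism to a permutation module of $G$, and one shows that its image is large. In \cite{KT} the permutation module is doubly transitive, and a large image is one which covers its heart. We use the permutation module on the cosets of a Sylow $p$-subgroup. We have no description of its submodules, but we show in Proposition~\ref{PRed} that a bounded product of suitable images is as large as possible.

The other tools are as follows: the theorem of Howlett and Lehrer \cite{HL} on Harish-Chandra restriction; the classical fact, going back to Gelfand and Graev, that Whittaker functions in a principal series live on the big cell; the notion of rank of a representation, due to Howe and developed for finite groups in \cite{GH,GLT}; and Whitehead's matrix identity, used as in \cite{DV}. No character values of $G$ are needed, so for $\ell=0$ we get a new proof of the covering results of \cite{LT}.

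\section{Preliminaries}

\subsection{More notation}\label{SNot}
The word {\em bounded} and the symbol $O(\cdot)$ always refer to absolute constants. Finitely many groups will be treated separately in \S\ref{SProof}. Until then we assume that $p\nmid|Z|$ and that $G$ is a central quotient of a finite group of simply connected type. So $G$ has a split $BN$-pair, and we write:
\begin{enumerate}
\item[$B=UT$] for the standard Borel subgroup, with $U=O_p(B)$ and $Z\leq T$;
\item[$U^-$] for the unipotent radical of the opposite Borel subgroup;
\item[$X_\al$] for the root subgroups of the $BN$-pair (non-abelian in some twisted groups);
\item[$\widehat N$] for the group of homomorphisms from a $p$-group $N$ to $\FF^\times$;
\item[$e_N$] for the idempotent $|N|^{-1}\sum_{x\in N}x$ of a $p$-subgroup $N$;
\item[$\FF^X$] for the algebra of all functions from a set $X$ to $\FF$.
\end{enumerate}
A parabolic subgroup $H=RL$ is {\em semistandard} if it is the conjugate of a standard parabolic subgroup by an element of the Weyl group. Here $R=O_p(H)$, and $L$ is the corresponding conjugate of the standard Levi subgroup.

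\subsection{Coefficient spaces}
A {\em coefficient space} is a nonzero subspace $A\subseteq\FF^G$ which is stable under left and right translations, and on which $Z$ acts by scalars. For subspaces $A,A'$ of a function algebra, $AA'$ denotes the span of the pointwise products. Every coefficient space contains a function with $f(1)\neq 0$, so a product of coefficient spaces is again one.

Let $M\neq 0$ be a module with a central character. The functions $g\mapsto\xi(gv)$, for $v\in M$ and $\xi\in M^*$, span a coefficient space $\cf(M)$, and
$$\cf(M\otimes M')=\cf(M)\cf(M').$$

\begin{Definition}
{\rm
Let $X,Y$ be subsets of $G$ containing $1$. A coefficient space $A$ {\em reduces $X$ to $Y$} if some $f\in A$ with $f(1)\neq0$ vanishes on $X\setminus YZ$. It is {\em full on} a subgroup $H$ if it reduces $H$ to $\{1\}$.
}
\end{Definition}

The following remarks will be used without comment. If $A$ reduces $X$ to $Y$ and $A'$ reduces $Y$ to $Y'$, then $AA'$ reduces $X$ to $Y'$. If $A$ is full on $H$, then it is full on all subgroups and all conjugates of $H$, and $AA'$ is full on $H$ for every coefficient space $A'$.

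We say that {\em a bounded product} of spaces of a certain kind is full on $H$ if, for some absolute constant $c$, every product of $c$ or more such spaces is full on $H$. The factors need not be equal. A bounded number of such statements can be combined with each other and substituted into each other.

\begin{Lemma}\label{LFree}
Let $M,M'$ be $\FF G$-modules with central characters $\la,\la'$. If $\cf(M)$ and $\cf(M')$ are full on $G$, then $(\la\la')\uar^G$ is a direct summand of $M\otimes M'$.
\end{Lemma}

\begin{proof}
After factoring out $O_\ell(Z)$ we may assume that $\ell\nmid|Z|$. Then $\la\uar^G$ is projective. It is the sum of the projective covers $P(X)$ of the irreducible modules $X$ with central character $\la$, each taken $\dim X$ times.

The translates of a nonzero function in $\cf(M)$ supported on $Z$ span a copy of $\la\uar^G$, and this is all of $\cf(M)$. Under right translation $\cf(M)$ is a quotient of a sum of copies of $M$. Hence $P:=\bigoplus_XP(X)$, with each $X$ taken once, is a summand of $M$. We also have
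$$(\dim M')^2\geq\dim\cf(M')=|G/Z|\geq(\dim X)^2$$
for every irreducible $X$.

Let $Y\in\IBr(G)$ have central character $\la\la'$. The multiplicity of $P(Y)$ in the projective module $P\otimes M'$ is
$$\dim\Hom_G(P\otimes M',Y)=\dim\Hom_G(P,Y\otimes (M')^*).$$
This is the composition length of $Y\otimes(M')^*$. Each composition factor has dimension at most $\dim M'$, so the length is at least $\dim Y$.
\end{proof}

\subsection{Some Clifford theory}
Let $N\leq G$ be a $p$-subgroup. We say that $\chi\in\widehat N$ {\em occurs} in a coefficient space $A$ if some nonzero $f\in A$ satisfies $f(xg)=\chi(x)f(g)$ for all $x\in N$ and $g\in G$. After a right translation and scaling we may take $f(1)=1$. So if $\chi$ occurs in $A$ and $\chi'$ occurs in $A'$, then $\chi\chi'$ occurs in $AA'$. The set of characters occurring in $A$ is stable under $N_G(N)$. For $A=\cf(M)$ it consists of the linear constituents of the restriction of $M$ to $N$.

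\begin{Lemma}\label{LCl}
Let $A$ be a coefficient space and $N\leq G$ be a $p$-subgroup.
\begin{enumerate}
\item[{\rm (i)}] If $A$ is full on $N$ then every $\chi\in\widehat N$ occurs in $A$. The converse holds if $N$ is abelian.
\item[{\rm (ii)}] If $H\leq N_G(N)$ and $\chi\in\widehat N$ occurs in $A$, then $A$ reduces $H$ to $\Stab_H(\chi)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Note that $N\cap Z=1$. If $f\in A$ vanishes on $N\setminus\{1\}$ but not at $1$, then $g\mapsto\sum_{x\in N}\chi(x)^{-1}f(xg)$ shows that $\chi$ occurs. Conversely, if all $\chi$ occur, then some function in $A$ restricts to $\sum_\chi\chi$ on $N$.

(ii) Take $f\in A$ with $f(xg)=\chi(x)f(g)$ and $f(1)=1$. Replace it by the function $g\mapsto|N|^{-1}\sum_{x\in N}\chi(x)^{-1}f(gx)$. This keeps both properties, and now also $f(gx)=\chi(x)f(g)$. For $h\in H$ and $x\in N$ we get
$$\chi(x)f(h)=f(xh)=\chi(h^{-1}xh)f(h).$$
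So $f(h)=0$ unless $h$ fixes $\chi$.
\end{proof}

\subsection{Some facts on parabolic subgroups}\label{SPar}
We use the following standard facts, see \cite{Ca,GLS}. Let $H=RL$ be a proper semistandard parabolic subgroup. Then $U\cap H=(U\cap R)(U\cap L)$, and $R(U^-\cap L)$ is the conjugate of $U$ by an element of the Weyl group. Moreover, $C_H(R)\leq RZ$. By coprime action, a $p'$-element of $H$ which centralizes all factors of an $H$-invariant series of $R$ therefore lies in $Z$.

The next result is the case of Borel subgroups in the main theorem of \cite{HL}, see also \cite{DD}. It needs only that $p$ is invertible in $\FF$.

\begin{Theorem}\label{THL} {\rm \cite{HL}}
Let $U_1,U_2$ be conjugates of $U$ by elements of the Weyl group. Then right multiplication by $e_{U_2}$ is an isomorphism $\FF Ge_{U_1}\to\FF Ge_{U_2}$. Equivalently, for every $\FF G$-module $M$ the map $M^{U_2}\to M^{U_1}$, $v\mapsto e_{U_1}v$, is bijective.
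\end{Theorem}

\section{Basic reductions}

\subsection{Mapping to the permutation module}
The functions on $G$ which are right $U^-$-invariant form the permutation module $(1_{U^-})\uar^G$. The next lemma says that the part of a coefficient space lying in this module is large if the restriction to a parabolic subgroup is large.

\begin{Lemma}\label{LPerm}
Let $H=RL$ be a proper semistandard parabolic subgroup, and let $A$ be a coefficient space which is full on $H$. Then there is $h\in A$ such that
\begin{enumerate}
\item[{\rm (i)}] $h(rgu)=h(g)$ for all $r\in R$, $g\in G$, $u\in U^-$;
\item[{\rm (ii)}] $h(1)\neq0$, and $h$ vanishes on $L\setminus(U^-\cap L)Z$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Set $U_1:=R(U^-\cap L)$. Take a function in $A$ which vanishes on $H\setminus Z$ but not at $1$, and average it over $U_1$ on both sides. The resulting function $f$ vanishes on $H\setminus U_1Z$, and $f(1)\neq0$.

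Let $M$ be the space of left $R$-invariant functions in $A$. It is a $G$-module under right translation, and $f\in M^{U_1}$. By Theorem~\ref{THL}, $f=e_{U_1}h$ for some $h\in M^{U^-}$. This $h$ satisfies (i). As $L$ normalizes $R$, for $l\in L$ we have
$$f(l)=\frac1{|U_1|}\sum_{r\in R}\ \sum_{u\in U^-\cap L}h(lru)=h(l).$$
This gives (ii).
\end{proof}

\subsection{Reduction to parabolic subgroups}

\begin{Proposition}\label{PRed}
Let $\HC$ be a set of proper semistandard parabolic subgroups. Assume that:
\begin{enumerate}
\item[{\rm (i)}] there are $H_1',\dots,H_a'\in\HC$ containing $B$ such that each simple root subgroup lies in the Levi subgroup of one of them;
\item[{\rm (ii)}] there are $H_1,\dots,H_b\in\HC$, with unipotent radicals $R_1,\dots,R_b$, such that $U\cap R_1\cap\dots\cap R_{i-1}\leq H_i$ for $1\leq i\leq b$, and $U\cap R_1\cap\dots\cap R_b=1$.
\end{enumerate}
Then a product of $2(a+b)$ coefficient spaces, each full on all members of $\HC$, is full on $G$.
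\end{Proposition}

\begin{proof}
1) We show that the first $a$ spaces reduce $G$ to the big cell $UTU^-$. For a simple root $\al$, the group $X_\al$ is a quotient of $U$. So there is $\psi_\al\in\widehat U$ which is nontrivial on $X_\al$ and trivial on all other positive root subgroups. Write $H_i'=R_i'L_i'$. Assign each simple root $\al$ to one index $i$ with $X_\al\leq L_i'$, and let $\psi_i$ be the product of the $\psi_\al$ assigned to $i$. Then $\psi_i$ is trivial on $R_i'$.

Let $h_i'$ be the function given by Lemma~\ref{LPerm} for $H_i'$ and the $i$th space, and set
$$f_i(g):=\sum_{x\in U\cap L_i'}\psi_i(x)^{-1}h_i'(xg).$$
Then $f_i(1)=h_i'(1)\neq0$, and $f_i(xgu)=\psi_i(x)f_i(g)$ for $x\in U$, $u\in U^-$. Hence $f:=f_1\cdots f_a$ satisfies $f(1)\neq 0$ and $f(xgu)=\psi(x)f(g)$, where $\psi$ is nontrivial on every simple root subgroup.

Every double coset $UgU^-$ contains a representative $\dot w$ of an element $w$ of the Weyl group. If $w\neq1$, there is a simple root $\al$ with $\dot w^{-1}X_\al\dot w\leq U^-$. For $x\in X_\al$ we then have $\psi(x)f(\dot w)=f(x\dot w)=f(\dot w)$, whence $f(\dot w)=0$. So $f$ vanishes outside $UTU^-$.

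2) Let $h_1,\dots,h_b$ be the functions given by Lemma~\ref{LPerm} for $H_1,\dots,H_b$ and the next $b$ spaces. Suppose that $fh_1\cdots h_b$ does not vanish at $g$. By 1), $g=xtu$ with $x\in U$, $t\in T$, $u\in U^-$.

We claim that $x\in R_1\cap\dots\cap R_i$ for all $i$, and that $t\in Z$. If $x\in R_1\cap\dots\cap R_{i-1}$, then $x\in U\cap H_i$ by (ii). Write $x=ry$ with $r\in R_i$ and $y\in U\cap L_i$, where $L_i$ is the Levi subgroup of $H_i$. Then $0\neq h_i(g)=h_i(yt)$, so $yt\in U^-Z$. Since $B\cap U^-Z=Z$, we get $y=1$ and $t\in Z$. This proves the claim.

By (ii) we now have $x=1$. So the product of $a+b$ spaces reduces $G$ to $U^-$.

3) By 2) and conjugation, the product of the remaining $a+b$ spaces reduces $G$ to $U$. It remains to note that $UZ\cap U^-Z=Z$.
\end{proof}

\section{Groups of bounded rank}\label{SSmall}
Let $G/Z$ be classical with natural module $\NC$, where groups of type $B$ in characteristic $2$ are viewed as symplectic groups. Set $n:=\dim\NC$ in the linear case, and let $n$ be the Witt index of $\NC$ otherwise. We say that $G$ has {\em large rank} if $n\geq100$. All other groups of Lie type are said to have {\em bounded rank}.

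In this section $G$ has bounded rank and $q>100$.

\subsection{Functions on $p$-groups}
Let $P$ be a $p$-group acted on by $T$. A {\em field series} of length $s$ is a $T$-invariant central series $1=N_0<N_1<\dots<N_s=P$ with the following property. Each factor can be identified with the additive group of a finite field of order greater than $100$, in such a way that $T$ induces the multiplications by a subgroup of index at most $3$ in the multiplicative group. Such a subgroup generates the field, so the factors are nontrivial irreducible $T$-modules.

\begin{Lemma}\label{LSeries}
The groups $U$ and $U^-$ have field series of bounded length.
\end{Lemma}

\begin{proof}
The group $\langle X_\al,X_{-\al}\rangle$ has type $A_1$, ${}^2\!A_2$, ${}^2\!B_2$ or ${}^2G_2$. The factors of the upper central series of $X_\al$ are additive groups of fields with at least $q$ elements. The torus of the rank one group acts on them by multiplication with
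$$t^2;\qquad t^{2-q},\ t^{q+1};\qquad t,\ t^{\theta+1};\qquad t,\ t^{\theta+1},\ t^{\theta+2},$$
respectively, see \cite[Chapter 13]{Ca}. Here $t\in\FF_{q^2}^\times$ in the second case, and $\theta$ is the automorphism of $\FF_q$ whose square is the $p$th power map. In all cases these elements form a subgroup of index at most $3$. As $T$ is abelian, it also acts by field multiplications.

Intersecting $U$ with its conjugates along a reduced word for the longest element of the Weyl group, we get a $T$-invariant subnormal series of $U$ whose factors are the $X_\al$, $\al>0$. Now take a chief series of $B$ below $U$. Its factors are centralized by $U$, so they are irreducible for $T$. By the Jordan--H\"older theorem for groups with operators, they are the modules just described. The same argument applies to $U^-$.
\end{proof}

We call a nonzero subspace $A\subseteq\FF^P$ {\em separating} if it is stable under $T$ and under left translations, and for any $x\neq y$ in $P$ there is $f\in A$ with $f(x)\neq f(y)$.

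\begin{Lemma}\label{LNil}
If $P$ has a field series of length $s$, then the product of any $12^s$ or more separating subspaces equals $\FF^P$.
\end{Lemma}

\begin{proof}
A nonzero left invariant space contains a function which does not vanish at a prescribed point. So extra factors do no harm. We apply induction on $s$, the case $s=0$ being clear. Let $A_1,A_2,\dots$ be separating, and set $N:=N_1$. Decompose $A_i=\bigoplus_{\chi\in\Sigma_i}A_{i,\chi}$ into nonzero eigenspaces for $N$. Each $A_{i,\chi}$ is left invariant, as $N$ is central. The set $\Sigma_i\subseteq\widehat N$ is $T$-invariant and contains a nontrivial character.

1) We show that the product of any three of the sets $\Sigma_i$ is $\widehat N$. Identify $\widehat N$ with a field of order $Q>100$. Each $\Sigma_i$ contains a coset $\Gamma_i$ of a multiplicative subgroup of order $\gamma\geq(Q-1)/3$. By Parseval's identity, the sum of a nontrivial complex additive character over $\Gamma_i$ has absolute value at most $\sqrt Q$. Using Parseval's identity again, we see that each element of the field has at least $(\gamma^3-Q^{3/2}\gamma)/Q$ representations as a sum of elements of $\Gamma_1,\Gamma_2,\Gamma_3$. This number is positive.

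It follows that $A_1A_2A_3$ restricts onto $\FF^N$.

2) Let $A'$ be the space of $N$-invariant functions in $A_1\cdots A_9$. It is nonzero by 1). We claim that it is a separating subspace of $\FF^{P/N}$. Consider
$$K:=\{y\in P\mid f(xy)=f(x)\text{ for all }f\in A',\ x\in P\}.$$
This is a $T$-invariant subgroup containing $N$. By left invariance, the claim amounts to $K=N$.

Fix $i\leq 9$ and $\chi\in\Sigma_i$. By 1), the product of the other eight spaces contains an eigenfunction $h$ for $\chi^{-1}$ with $h(1)\neq0$. Then $f(y)h(y)=f(1)h(1)$ for all $f\in A_{i,\chi}$ and $y\in K$. Choosing $f(1)\neq0$ shows that $h(y)\neq0$. Set $\tilde\chi(y):=h(1)/h(y)$. Applying the identity to the left translates of $f$, we get
$$f(xy)=\tilde\chi(y)f(x)\qquad(f\in A_{i,\chi},\ x\in P,\ y\in K).$$
So $\tilde\chi\in\widehat K$ extends $\chi$ and is determined by $A_{i,\chi}$. The set $\tilde\Sigma_i$ of these characters is $T$-invariant. Their kernels intersect trivially because $A_i$ is separating. Hence $K$ is abelian and $\tilde\Sigma_i$ generates $\widehat K$.

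Set $S_1:=\tilde\Sigma_1\tilde\Sigma_2\tilde\Sigma_3$, $S_2:=\tilde\Sigma_4\tilde\Sigma_5\tilde\Sigma_6$ and $S_3:=\tilde\Sigma_7\tilde\Sigma_8\tilde\Sigma_9$. By 1), each $S_j$ restricts onto $\widehat N$. An element of $S_1S_2S_3$ which is trivial on $N$ is afforded by a nonzero function in $A'$, so it is trivial on $K$. Two elements of $S_1S_2$ with the same restriction to $N$ are therefore inverse to the same element of $S_3$. Thus
$$|S_1S_2|\leq|N|\leq|S_2|,$$
and so $\sigma S_2=S_1S_2$ for all $\sigma\in S_1$.

Let $J:=\{\sigma\in\widehat K\mid \sigma S_2=S_2\}$. This is a $T$-invariant subgroup of order at most $|N|$. We have shown that $S_1$ lies in one coset of $J$, and hence so does $\tilde\Sigma_1$. This coset is fixed by $T$ and generates $\widehat K/J$. But $K$, and hence $\widehat K$, has no trivial $T$-composition factors. So $J=\widehat K$, and $K=N$ as claimed.

3) By 2) and induction, the product of $9\cdot12^{s-1}$ separating spaces contains the characteristic function of $N$. By 1), three more factors give the characteristic function of $\{1\}$, whose left translates span $\FF^P$.
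\end{proof}

\subsection{Restricting to minimal parabolics}

\begin{Lemma}\label{LMin}
A bounded product of spaces $\cf(V)$, with $V\in\IBr(G)$ nontrivial, is full on $B$. If the $BN$-pair has rank at least $2$, the same holds for each parabolic subgroup $H=\langle B,X_{-\al}\rangle$ with $\al$ simple.
\end{Lemma}

\begin{proof}
As $U$ is faithful on $V$, the restriction of $\cf(V)$ to $U$ is separating. By Lemmas~\ref{LSeries} and~\ref{LNil}, a bounded product of these spaces is full on $U$. So we may work with spaces which are full on $U$. By Lemma~\ref{LCl}(i), all linear characters of all subgroups of $U$ occur in them.

Choose a nontrivial character $\chi_i$ of each factor $N_i/N_{i-1}$ of a field series of $U$. An element of $T$ which fixes $\chi_i$ centralizes this factor. By \S\ref{SPar}, the common stabilizer of the $\chi_i$ in $B$ is $UZ$. So a bounded product reduces $B$ to $U$ by Lemma~\ref{LCl}(ii), and one more factor makes it full on $B$.

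Now let the rank be at least $2$, and let $H^+$ be the normal closure of $U$ in $H$. It contains $p'$-elements outside $Z$. By \S\ref{SPar}, $H^+$ acts nontrivially on some chief factor $D$ of $H$ inside $O_p(H)$. As $\widehat D$ is irreducible for $H$, the group $H^+$ fixes no nontrivial character of $D$. On the other hand, the $p$-group $U$ fixes some $1\neq\chi\in\widehat D$.

Note that $U$ has just two orbits on $H/B$. So a subgroup of $H$ which contains $U$ and does not lie in $B$ is transitive on $H/B$, and hence contains $H^+$. It follows that $\Stab_H(\chi)\leq B$. By Lemma~\ref{LCl}(ii), a space which is full on $U$ reduces $H$ to $B$.
\end{proof}

\subsection{Passing to the whole group}

\begin{Proposition}\label{PSmall}
Let $G$ have bounded rank and $q>100$. Then a bounded product of spaces $\cf(V)$, with $V\in\IBr(G)$ nontrivial, is full on $G$.
\end{Proposition}

\begin{proof}
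Case 1: the $BN$-pair has rank at least $2$. Let $\HC$ consist of the Weyl group conjugates of the parabolic subgroups $H$ in Lemma~\ref{LMin}. Condition (i) of Proposition~\ref{PRed} is clear. Choose a gallery $B=B_0,B_1,\dots,B_b=U^-T$ of minimal length in the standard apartment, and set $H_i:=\langle B_{i-1},B_i\rangle$. Then $R_i=O_p(B_{i-1})\cap O_p(B_i)$, so condition (ii) holds too. Now apply Lemma~\ref{LMin} and Proposition~\ref{PRed}.

Case 2: the rank is $1$, so that $G$ is doubly transitive on $G/B$. By Lemma~\ref{LMin}, it suffices to show that a bounded product of spaces $A$ which are full on $B$ reduces $G$ to $B$. For a homomorphism $\vartheta:B/U\to\FF^\times$ set
$$A_\vartheta:=\{f\in A\mid f(gb)=\vartheta(b)f(g)\text{ for all }g\in G,\ b\in B\}.$$

We claim that some $A_\vartheta$ contains a non-constant function. Assume not, and let $M$ be the space of right $U$-invariant functions in $A$. The abelian group $T$ acts on $M$ by right translation, and all its eigenvectors are constant. So $M$ contains the constants, and all its $T$-composition factors are trivial. As $A$ is full on $B$ and $T\neq Z$, the space $M$ also contains a non-constant function. Hence there is a non-constant $f\in M$ which is fixed by $T$ modulo constants. For $x\in G$, the function $g\mapsto f(xg)-f(g)$ is then right $B$-invariant, so it is a constant $c(x)$. The map $c:G\to\FF$ is an additive homomorphism. Since $G$ is perfect, $c=0$ and $f$ is constant, a contradiction.

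Fix $\vartheta$ as in the claim. Then $A_\vartheta$ is a $G$-module under left translation, and its dimension is greater than $1$ because $G$ is perfect. Evaluation defines a non-constant $G$-equivariant map from $G/B$ to the projective space of $A_\vartheta^*$. By primitivity this map is injective. In other words,
\begin{equation}\label{ESep}
\text{if $gB\neq g'B$ then $f(g)\neq0=f(g')$ for some $f\in A_\vartheta$.}
\end{equation}
The space $A_\vartheta$ is stable under conjugation by $T$. So its restriction to $U^-$ is separating.

By Lemma~\ref{LNil}, a bounded product of such spaces $A_\vartheta$ (for varying $A$ and $\vartheta$) contains a function which vanishes on $U^-\setminus\{1\}$ but not at $1$. This function is an eigenvector for right translation by $B$, so it vanishes on $U^-B\setminus B$. The complement of $U^-B$ in $G$ is a single coset of $B$, and by (\ref{ESep}) one more factor removes it from the support.
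\end{proof}

\section{Abelian radicals and dimension bounds}\label{SLarge}
In this section and the next $G$ has large rank. Let $K$ be the field over which $\NC$ is defined, so that $K=\FF_{q^2}$ in the unitary case and $K=\FF_q$ otherwise. We describe elements of $G$ by matrices on $\NC$, which are defined up to scalars. The standard basis of $\NC$ is $v_1,\dots,v_n$ in the linear case. Otherwise it consists of hyperbolic pairs $v_i,v_i'$ for $1\leq i\leq n$ and at most two further vectors. The group $B$ stabilizes all subspaces $\langle v_1,\dots,v_i\rangle$. Set
$$m:=\lfloor n/3\rfloor.$$

\subsection{Ranks}\label{SRank}
In the linear case, a subspace $W$ is called {\em special} if its dimension is $m$ or $n-m$. In the other cases, the special subspaces are the maximal totally singular ones.

Let $W$ be any subspace in the linear case, and any totally singular subspace otherwise. Denote by $P_W$ its stabilizer in $G$, and set $R_W:=O_p(P_W)$. We define an abelian normal subgroup $Q_W$ of $P_W$, and describe its characters by means of a fixed nontrivial additive character of $\FF_q$. These characters will be written additively.

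In the linear case $Q_W:=R_W\cong\Hom(\NC/W,W)$. Its characters are the linear maps $\psi:W\to\NC/W$, and their {\em rank} has the usual meaning. The group $P_W$ contains $SL(W)\times SL(\NC/W)$, up to scalars.

In the other cases $Q_W$ consists of the elements of $R_W$ which act trivially on $W^\perp$. Its characters $\psi$ are the quadratic, alternating or Hermitian forms on $W$, according as $G$ is symplectic, orthogonal or unitary. Let $\be_\psi$ be the polarization of $\psi$ in the first case, and $\psi$ itself in the other two. The {\em rank} of $\psi$ is the rank of $\be_\psi$. The group $P_W$ induces at least $SL(W)$ on $W$.

For special $W$ and $V\in\IBr(G)$, let $\rk_W(V)$ be the largest rank of a character of $Q_W$ occurring in $\cf(V)$. The characters of rank zero form a proper subgroup of $\widehat{Q}_W$. If $V$ is nontrivial then $Q_W$ is faithful on $V$, and so $\rk_W(V)\geq1$.

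\subsection{A dimension bound}

\begin{Lemma}\label{LDim}
There is an absolute constant $c$ such that
$$\dim V\leq q^{\,cn\rk_W(V)}$$
for every special subspace $W$ and every $V\in\IBr(G)$.
\end{Lemma}

\begin{proof}
We may assume that $j:=\rk_W(V)\geq1$. For $X\subseteq G$ let $\mu(X)$ be the dimension of the span of $X$ in $\End(V)$. It depends only on the image of $X$ in $G/Z$, and is invariant under left and right translations. Moreover,
$$\mu(XY)\leq\mu(X)\mu(Y),\qquad\mu(X\cup Y)\leq\mu(X)+\mu(Y).$$
By Burnside's theorem, $\mu(G)=(\dim V)^2$. Next, $\mu(Q_W)$ is the number of distinct characters of $Q_W$ in $V$. There are $q^{O(jn)}$ characters of rank at most $j$. Call $X$ {\em small} if $\mu(X)\leq q^{O(jn)}$. Then $Q_W$ is small, and so are bounded products of small sets and unions of $q^{O(n)}$ translates of a small set. We have to show that $G$ is small.

In the non-linear cases we choose the basis so that $W=\langle v_1,\dots,v_n\rangle$. In all cases let $S=SL_n(K)$ be the natural subgroup acting on $\langle v_1,\dots,v_n\rangle$. Split $v_1,\dots,v_n$ into consecutive blocks of sizes $m,m,m$ and $n-3m\leq 2$. Let $E\leq S$ consist of the matrices $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ on the first two blocks.

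1) The group $E$ is conjugate to a subgroup of $Q_W$, so it is small. This is clear in the linear case. Otherwise $E\leq Q_{W'}$, where
$$W'=\langle v_1,\dots,v_m,v'_{m+1},\dots,v'_{2m},v_{2m+1},\dots,v_n\rangle.$$
The same is true after replacing $v_n$ by $v_n'$, and one of these two subspaces lies in the $G$-orbit of $W$.

2) The subgroup $SL_m(K)$ acting on the first block is small. Indeed, for $x\in GL_m(K)$ set
$$w(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-x^{-1}&1\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
d(x):=w(x)w(-1)=\diag(x,x^{-1}).$$
Then $d(x)d(y)d((yx)^{-1})=\diag(xyx^{-1}y^{-1},1)$. So the set of commutators of $GL_m(K)$ lies in a product of $18$ conjugates of $E$, and is small. Each conjugacy class of $GL_m(K)$ lies in a translate of this set, and there are $q^{O(n)}$ classes.

3) Let $P$ be the block upper triangular subgroup of $S$. Its unipotent radical lies in a product of six conjugates of $E$, and its Levi subgroup contains $SL_m(K)^3$ with index $q^{O(1)}$. So $P$ is small. There are at most $(n+1)^{16}$ double cosets of $P$ in $S$, so $S$ is small. This completes the linear case.

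In the other cases $\dim W^\perp/W\leq2$, so $Q_WS$ has index $q^{O(n)}$ in $P_W$. Hence $P_W$ is small. It has at most $n+1$ double cosets in $G$, so $G$ is small.
\end{proof}

\subsection{Sums of orbits}
Let $W$ be special. A coefficient space is called {\em $W$-large} if it has the form $\cf(V_1)\cdots\cf(V_k)$ with $V_i\in\IBr(G)$ and $\sum_i\rk_W(V_i)\geq m$.

\begin{Lemma}\label{LSum}
A bounded product of $W$-large spaces is full on $Q_W$.
\end{Lemma}

\begin{proof}
1) We first show that a $W$-large space has a subproduct in which a character of rank at least $m/2$ occurs. This is clear if some $\rk_W(V_i)\geq m/2$. Two characters of ranks $j,j'<m/2$ have $P_W$-conjugates which are supported on disjoint diagonal blocks (we apply this to $\be_\psi$ in the non-linear cases). The sum of these conjugates has rank $j+j'$. So we can add factors one at a time until the rank reaches $m/2$.

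By Lemma~\ref{LCl}(i), it remains to find an absolute constant $c$ such that the sum of any $c$ orbits of $P_W$ on characters of rank at least $m/2$ is all of $\widehat Q_W$. Let $\psi$ be such a character, and set $d:=\lfloor n/20\rfloor$. As $n\geq100$, a basis of a space of dimension at most $n$ splits into at most $24$ blocks of size at most $d$. We will show that $c=24^2$ works.

2) Let $G$ be linear. Choose a $d$-dimensional subspace $Y\leq W$ with $Y\cap\ker\psi=0$. If $x:W\to Y$ is a linear map vanishing on $Y$, then $1+x\in SL(W)$ and $\psi(1+x)=\psi+\psi x$. So the orbit of $\psi$ contains a coset of the group of all maps $W\to\psi(Y)$ which vanish on $Y$.

Using $SL(W)\times SL(\NC/W)$ we can move $Y$ and $\psi(Y)$ to arbitrary $d$-dimensional subspaces. Split bases of $W$ and $\NC/W$ into blocks as above. Since $\dim W\geq2d$, for each pair of blocks the orbit contains a coset of the group of matrices supported on that pair. These at most $24^2$ groups add up to $\widehat Q_W$, and we use one orbit for each of them.

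3) Let $G$ be non-linear. On a complement to $\rad\be_\psi$ the form $\psi$ is nondegenerate, of Witt index at least $m/4-1\geq d$. Choose a totally singular subspace $Y$ in this complement, with basis $y_1,\dots,y_d$. The linear forms $\xi_i:=\be_\psi(\cdot,y_i)$ are independent and vanish on $Y$. Let $\La$ be their span, and $\La'\supseteq\La$ be the space of all linear forms on $W$ which vanish on $Y$.

For linear forms $\xi,\eta$ let $\xi*\eta$ denote the quadratic form $\xi\eta$, the alternating form $\xi\wedge\eta$, or the Hermitian form $\xi\otimes\bar\eta+\eta\otimes\bar\xi$, as appropriate. Take $\eta_1,\dots,\eta_d\in\La'$ and set $x(w):=\sum_i\eta_i(w)y_i$. Then $1+x\in SL(W)$. Since $Y$ is totally singular,
$$\psi\circ(1+x)=\psi+\sum_{i=1}^d\xi_i*\eta_i.$$
So the orbit of $\psi$ contains a coset of the additive group $\La*\La'$ generated by all $\xi*\eta$ with $\xi\in\La$ and $\eta\in\La'$.

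Using $SL(W)$ we can move $\La\subseteq\La'$ to any flag in $W^*$ with dimensions $d$ and $n-d$. Split a basis of $W^*$ into blocks as above. For each pair of blocks, equal or not, choose a flag with the first block in $\La$ and the second in $\La'$. The forms $\xi*\eta$ generate $\widehat Q_W$, so the corresponding groups $\La*\La'$ add up to $\widehat Q_W$. We finish as in 2).
\end{proof}

\section{Restricting to maximal parabolic subgroups}

\subsection{From the radical to the parabolic}

\begin{Lemma}\label{LSub}
Let $Y$ be a finite dimensional vector space. There are at most ten subspaces of $Y$ whose common stabilizer in $GL(Y)$ consists of scalars. If $\dim Y\geq4$, they can be chosen of codimension at least $2$.
\end{Lemma}

\begin{proof}
There is nothing to prove if $\dim Y\leq 1$. If $Y=Y_0\oplus Y_0$, take the two summands and the graphs of $1,x,y$, where $x,y$ generate the algebra $\End(Y_0)$. If $\dim Y\geq 3$ is odd, do this in two different hyperplanes.
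\end{proof}

\begin{Lemma}\label{LMax}
Let $W$ be special, or let $G$ be non-linear and $W$ be totally singular of dimension $m$. Then a bounded product of spaces which are full on $Q_W$ is full on $P_W$.
\end{Lemma}

\begin{proof}
Write $P,R,Q$ for $P_W,R_W,Q_W$. In the non-linear cases we use the following observation. Every subspace of $W$ of even codimension equals $\rad\be_\psi$ for some $\psi\in\widehat Q$. Hence every subspace of codimension at least $2$ is the intersection of two such radicals.

1) We show that a product of three spaces which are full on $Q$ is full on $R$. In the linear case $R=Q$, so assume that $G$ is non-linear, and set $\NC_0:=W^\perp/W$. The subgroup $Q$ is central in $R$, and $R/Q\cong\Hom(\NC_0,W)$. For $\psi\in\widehat Q$, the pairing $(r,x)\mapsto\psi([r,x])$ on $R/Q$ is given by the tensor product of $\be_\psi$ with the nondegenerate form on $\NC_0$. So its radical is $\Hom(\NC_0,\rad\be_\psi)$.

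Let $A$ be full on $Q$. Take $f\in A$ with $f(1)=1$ which transforms by $\psi$ under left translation by $Q$, and set $f^\natural(g):=|R|^{-1}\sum_{x\in R}f(x^{-1}gx)$. Then $f^\natural\in A$, and for $r\in R$ we have
$$f^\natural(r)=f(r)\cdot\frac1{|R|}\sum_{x\in R}\psi([r,x]).$$
So $A$ reduces $R$ to the preimage of the radical of the pairing. Choosing two forms whose radicals meet trivially, we see that two spaces reduce $R$ to $Q$. The third reduces $Q$ to $\{1\}$.

2) By 1) and Lemma~\ref{LCl}, it now suffices to find a bounded number of characters of $Q$ and of $R/Q$ whose common stabilizer in $P$ is $RZ$. The group $R$ fixes all these characters, so we need only consider an element $l$ of a Levi subgroup.

Let $G$ be linear. If $l$ fixes $\psi:W\to\NC/W$, then it stabilizes the kernel and the image of $\psi$. Both $W$ and $\NC/W$ have dimension between $m$ and $3m$. So every subspace of $W$ is an intersection of three kernels, and every subspace of $\NC/W$ is a sum of three images. By Lemma~\ref{LSub}, a bounded number of characters force $l$ to be scalar on $W$ and on $\NC/W$. If $l$ also fixes one nonzero $\psi$, the two scalars agree and $l\in Z$.

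Let $G$ be non-linear. If $l$ fixes $\psi\in\widehat Q$, then it stabilizes $\rad\be_\psi$. By Lemma~\ref{LSub} and the observation above, a bounded number of characters force $l$ to act on $W$ as a scalar $a$. Fixing a nonzero form gives $a^2=1$, or $a^{q+1}=1$ in the unitary case. So $l$ also acts as $a$ on $\NC/W^\perp$. If $\NC_0=0$, this shows that $l\in Z$.

Otherwise we also use the characters of $R/Q$, which are the linear maps $W\to\NC_0$. Since $\dim\NC_0\leq5m$, every subspace of $\NC_0$ is a sum of the images of five such maps. By Lemma~\ref{LSub}, a bounded number of them force $l$ to be scalar on $\NC_0$. Fixing one nonzero map forces this scalar to be $a$. So again $l\in Z$.
\end{proof}

\subsection{Passing to the whole group}

\begin{Proposition}\label{PLarge}
There is an absolute constant $C_1$ such that, if $G$ has large rank and $V_1,\dots,V_k\in\IBr(G)$ satisfy $\prod_i\dim V_i\geq|G|^{C_1}$, then $\cf(V_1)\cdots\cf(V_k)$ is full on $G$.
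\end{Proposition}

\begin{proof}
1) We have $|G|\geq q^{n^2/2}$. By Lemma~\ref{LDim}, there is an absolute constant $C_0$ such that a product of spaces $\cf(V_i)$ with $\prod\dim V_i\geq|G|^{C_0}$ is $W$-large for all special $W$. As $\dim V_i\leq|G|$, our list contains at least $\lfloor C_1/(C_0+1)\rfloor$ disjoint sublists of this kind. So it suffices to show that a bounded product of spaces which are $W$-large for all special $W$ is full on $G$.

In the non-linear cases a totally singular subspace $W$ lies in a special subspace $W'$, and then $Q_W\leq Q_{W'}$. By Lemmas~\ref{LSum} and~\ref{LMax}, a bounded product is therefore full on $P_W$ for each $W$ as in Lemma~\ref{LMax}. It remains to check the conditions of Proposition~\ref{PRed} for such subgroups, with $a$ and $b$ bounded. We take $H_i:=P_{W_i}$ for the coordinate subspaces $W_i$ defined below.

2) In the linear case set
$$W_1:=\langle v_1,\dots,v_m\rangle,\quad W_2:=\langle v_1,\dots,v_{n-m}\rangle,\quad W_3:=\langle v_{m+1},\dots,v_{2m}\rangle.$$
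Then $H_1$ and $H_2$ are distinct maximal parabolic subgroups containing $B$, which gives condition (i). The group $R_1\cap R_2$ consists of the maps $1+x$ with $x(\NC)\leq W_1$ and $x(W_2)=0$. It lies in $H_3$ because $W_3\leq W_2$, and it meets $R_3$ trivially because $W_1\cap W_3=0$. This gives condition (ii).

3) In the other cases set
\begin{align*}
W_1&:=\langle v_1,\dots,v_m\rangle,& W_2&:=\langle v_1,\dots,v_n\rangle,\\
W_3&:=\langle v_1,\dots,v_m,v'_{m+1},\dots,v'_n\rangle,& W_4&:=\langle v_{m+1},\dots,v_{2m}\rangle.
\end{align*}
Again $H_1$ and $H_2$ contain $B$ and give condition (i). The group $R_1$ stabilizes all subspaces between $W_1$ and $W_1^\perp$, so $R_1\leq H_3$. The group $R_1\cap R_2\cap R_3$ fixes $v_i$ and $v_i'$ for all $i>m$. So it lies in the Levi subgroup of $H_4$, and meets $R_4$ trivially. This gives condition (ii).
\end{proof}

\section{Proofs of main results and further remarks}\label{SProof}

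\subsection{Proof of Theorem~\ref{main}}
We first find an absolute constant $C_2$ such that $\cf(V_1)\cdots\cf(V_k)$ is full on $G$ whenever $\prod_i\dim V_i\geq|G|^{C_2}$. For groups of large rank this is Proposition~\ref{PLarge}. The inequality implies that at least $C_2$ of the $V_i$ are nontrivial. So for groups of bounded rank with $q>100$ we can apply Proposition~\ref{PSmall}.

Finitely many groups remain, among them all those excluded in \S\ref{SNot}. For these we argue as in \cite{BK}. An element $g\notin Z$ is not scalar on a nontrivial $V\in\IBr(G)$, so some $f\in\cf(V)$ has $f(1)\neq0=f(g)$. Hence any product of $|G|$ such spaces is full on $G$, and it suffices to take $C_2$ larger than the orders of these groups.

Now set $C:=2C_2+1$. As $\dim V_i\leq |G|$, we can write $V_1\otimes\dots\otimes V_k=M\otimes M'$, where $M$ and $M'$ are subproducts of dimension at least $|G|^{C_2}$. Then $\cf(M)$ and $\cf(M')$ are full on $G$. The theorem follows from Lemma~\ref{LFree}, whose proof is valid for every finite group. \qed

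\subsection{Proofs of the corollaries}
By the bounds of Landazuri and Seitz \cite{LS}, there is an absolute constant $\varepsilon>0$ such that
\begin{equation}\label{ELS}
\dim V\geq|G|^{\varepsilon/r}
\end{equation}
for every nontrivial $V\in\IBr(G)$, where $r$ is the rank of $G$. Corollary~\ref{CRank} follows from this and Theorem~\ref{main}.

Let $G$ be simple, $V\in\IBr(G)$ be nontrivial, and $k:=\lceil C\log|G|/\log\dim V\rceil$. By Theorem~\ref{main}, $X\otimes V^{\otimes k}$ has a nonzero free summand for every $X\in\IBr(G)$. So it has every irreducible module as a composition factor, and there is a path of length $k$ from $X$ to every vertex of $\MC(G,V)$. This gives the upper bound in Corollary~\ref{CMcKay}.

The distance from the trivial module to $Y\in\IBr(G)$ is at least $\log\dim Y/\log\dim V$. So for the lower bound we need an irreducible module $Y$ with $\dim Y\geq|G|^{c_1}$. For groups of bounded rank use (\ref{ELS}). For groups of large rank, take a special subspace $W$ and a character $\psi$ of $Q_W$ of rank at least $m/2$. It appears in some composition factor $Y$ of $\FF G$, and so does its whole $P_W$-orbit. By the proof of Lemma~\ref{LSum}, this orbit has at least $q^{d^2}$ elements, where $d=\lfloor n/20\rfloor$. Since $|G|\leq q^{O(n^2)}$, we are done. \qed

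\subsection{Limits of the result}

\begin{Remark}\label{RDef}
{\rm
The assumption $\ell\neq p$ is necessary. Let $\ell=p\geq5$, $G=PSL_2(p)$, and let $V$ be the irreducible module of dimension $3$. The composition factors of $V^{\otimes k}$ have dimension at most $2k+1$. So the Steinberg module lies at distance at least $(p-1)/2$ from the trivial module, while $\log|G|/\log\dim V=O(\log p)$.
}
\end{Remark}

\begin{Remark}
{\rm
The constant $C$ given by our proof is effective but very large, mainly because of Lemma~\ref{LNil} and the treatment of the finitely many small groups. Our argument says nothing about the alternating groups of degree $n$ in characteristic $0<\ell\leq n$, and we do not know whether (\ref{EDiam}) holds for them.
}
\end{Remark}

\small
\begin{thebibliography}{BDLT}

\bibitem[BDLT]{BDLT} G. Benkart, P. Diaconis, M. W. Liebeck and P. H. Tiep, Tensor product Markov chains, {\em J. Algebra} {\bf 561} (2020), 17--83.

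\bibitem[BeK]{BeK} C. Bessenrodt and A. Kleshchev, On tensor products of modular representations of symmetric groups, {\em Bull. London Math. Soc.} {\bf 32} (2000), 292--296.

\bibitem[BLST]{BLST} R. Bezrukavnikov, M. W. Liebeck, A. Shalev and P. H. Tiep, Character bounds for finite groups of Lie type, {\em Acta Math.} {\bf 221} (2018), 1--57.

\bibitem[BK]{BK} R. M. Bryant and L. G. Kov\'acs, Tensor products of representations of finite groups, {\em Bull. London Math. Soc.} {\bf 4} (1972), 133--135.

\bibitem[Ca]{Ca} R. W. Carter, {\em Simple Groups of Lie Type}, Wiley, London, 1972.

\bibitem[DV]{DV} R. K. Dennis and L. N. Vaserstein, On a question of M. Newman on the number of commutators, {\em J. Algebra} {\bf 118} (1988), 150--161.

\bibitem[DD]{DD} R. Dipper and J. Du, Harish-Chandra vertices, {\em J. Reine Angew. Math.} {\bf 437} (1993), 101--130.

\bibitem[Gi]{Gi} N. Gill, A Rodgers--Saxl type conjecture for characters, online note.

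\bibitem[Gl]{Gl} D. Gluck, Sharper character value estimates for groups of Lie type, {\em J. Algebra} {\bf 174} (1995), 229--266.

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, {\em The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., Providence, 1998.

\bibitem[GLT]{GLT} R. M. Guralnick, M. Larsen and P. H. Tiep, Character levels and character bounds for finite classical groups, {\em Invent. Math.} {\bf 235} (2024), 151--210.

\bibitem[GH]{GH} S. Gurevich and R. Howe, Small representations of finite classical groups, in: {\em Representation Theory, Number Theory, and Invariant Theory}, Progr. Math. {\bf 323}, Birkh\"auser, 2017, 209--234.

\bibitem[HSTZ]{HSTZ} G. Heide, J. Saxl, P. H. Tiep and A. E. Zalesski, Conjugacy action, induced representations and the Steinberg square for simple groups of Lie type, {\em Proc. London Math. Soc.} {\bf 106} (2013), 908--930.

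\bibitem[HL]{HL} R. B. Howlett and G. I. Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups, {\em J. Algebra} {\bf 165} (1994), 172--183.

\bibitem[KT]{KT} A. S. Kleshchev and P. H. Tiep, Representations of the general linear groups which are irreducible over subgroups, {\em Amer. J. Math.} {\bf 132} (2010), 425--473.

\bibitem[LS]{LS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, {\em J. Algebra} {\bf 32} (1974), 418--443.

\bibitem[LT]{LT} M. Larsen and P. H. Tiep, Uniform character bounds for finite classical groups, {\em Ann. of Math.} {\bf 200} (2024), 1--70.

\bibitem[LST1]{LST1} M. W. Liebeck, A. Shalev and P. H. Tiep, On the diameters of McKay graphs for finite simple groups, {\em Israel J. Math.} {\bf 241} (2021), 449--464.

\bibitem[LST2]{LST2} M. W. Liebeck, A. Shalev and P. H. Tiep, McKay graphs for alternating and classical groups, {\em Trans. Amer. Math. Soc.} {\bf 374} (2021), 5651--5676.

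\bibitem[MS]{MS} N. Monteiro and A. Stasinski, A tensor square theorem for characters of $GL_n(q)$, arXiv:2609.17319.

\bibitem[Sa]{Sa} J. Saxl, The complex characters of the symmetric groups that remain irreducible in subgroups, {\em J. Algebra} {\bf 111} (1987), 210--219.

\bibitem[Se]{Se} M. Sellke, Covering $\mathrm{Irrep}(S_n)$ with tensor products and powers, {\em Math. Ann.} {\bf 388} (2024), 831--865.

\end{thebibliography}

\end{document}
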